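\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ren}{\RR^N}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\bx}{\bar x}
\newcommand{\by}{\bar y}
\newcommand{\bt}{\bar t}

\begin{document}

\title{\textbf{Optimal regularity and time reversal for the\\ fractional $p$-Laplacian evolution equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the smoothing effect of the fractional $p$-Laplacian evolution equation with $p>2$ and $0<s<1$. Let $\gamma=sp/(p-2)$. We prove that bounded solutions are $C^\gamma$ in space, and that this is optimal, in the whole range $p\ge 2/(1-s)$, that is $\gamma\le1$, and also for $\gamma$ slightly larger than 1. For $p>2/(1-s)$ no further smoothing takes place: the pointwise H\"older classes and the set of points of differentiability do not depend on time. For $p\ge2/(1-s)$ the Cauchy problem has the backward uniqueness property. Finally, if $p>2/(1-s)$ and $p\ge3$, the linearized operator along every bounded solution in $\ren$ is a bounded operator, with norm at most $C/t$. This leads to an exact description of the range of the semigroup, on which the flow can be run backwards.
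\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}\label{sec.intro}

This paper deals with the regularity of the solutions of the fractional $p$-Laplacian evolution equation. V\'azquez \cite{V16} described the Dirichlet problem for this equation when $p>2$, and closed his paper with a list of open questions. Two of them are our subject: how regular the solutions are, and whether the equation should be regarded as degenerate parabolic, like its local counterpart.

We show that both answers change at $p=2/(1-s)$. Below this value the gradient of a solution is H\"older continuous, by a recent theorem of Giovagnoli, Jesus and Silvestre \cite{GJS2}. Above it we find a behaviour with no analogue for the standard $p$-Laplacian. Solutions gain a precise amount of regularity at the initial instant and none afterwards, and their evolution for $t>0$ can be reversed.

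The equation is
\begin{equation}\label{eq}
\partial_tu+\LL u=0,\qquad \LL u(x)={\rm p.v.}\int_{\ren}\frac{\Phi(u(x)-u(y))}{|x-y|^{N+sp}}\,dy,
\end{equation}
with $N\ge1$, $0<s<1$, $p>2$ and $\Phi(z)=|z|^{p-2}z$. We call Problem DP the problem in a smooth bounded domain $\Omega$ with $u=0$ outside of $\Omega$, and Problem CP the Cauchy problem, where $\Omega=\ren$. Everything is governed by the exponent
\begin{equation}
\gamma=\frac{sp}{p-2}\,.
\end{equation}
Note that $\gamma\le1$ exactly when $p\ge2/(1-s)$. Since $r^{\gamma}u(x/r,t)$ is a solution together with $u$, no a priori estimate in terms of the size of the solution can have a H\"older exponent above $\gamma$. Our results are the following.

\medskip

\noindent (A) {\sl Optimal regularity.} There is $\alpha_0(N,p)>0$ such that, for $\gamma<1+\alpha_0$, all bounded local solutions are $C^\gamma$ in space (Lipschitz if $\gamma=1$). The bound
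\begin{equation}\label{univ}
[u(t)]_{\gamma}\le C\,t^{-1/(p-2)}
\end{equation}
holds with a constant independent of the solution, globally for Problem CP and in the interior for Problem DP. There are solutions whose second differences are not $o(|h|^\gamma)$.

\smallskip

\noindent (B) {\sl Persistence of singularities.} If $\gamma<1$, the set of points where $u(\cdot,t)$ is differentiable is the same for all $t>0$. So is the set where it is H\"older continuous with a given exponent $\theta\le1$. Corners never disappear, and there are solutions of Problem DP that remain nowhere differentiable in an open set for all times.

\smallskip

\noindent (C) {\sl Backward uniqueness.} If $\gamma\le1$, two bounded solutions in $\ren$ that agree at one time agree at all earlier times.

\smallskip

\noindent (D) {\sl The range of the semigroup.} Let $\gamma<1$ and $p\ge3$; the second condition follows from the first if $s\ge1/3$. A bounded continuous function $f$ is the value at a positive time of a bounded solution in $\ren$ if and only if
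\begin{equation}\label{Lambda}
\Lambda(f):=\sup_{x\in\ren}\int_{\ren}\frac{|f(x)-f(y)|^{p-2}}{|x-y|^{N+sp}}\,dy<\infty .
\end{equation}
The time for which the equation can be solved backwards from $f$ is comparable to $1/\Lambda(f)$.

\medskip

Up to a constant, the integrand in \eqref{Lambda} is the kernel of the linearization of $\LL$ at $f$. So in the range of (D) the linearized operator has order zero at every point and every positive time, however rough the data are. In this sense the equation degenerates everywhere, and not only at the critical points of the solution.

\medskip

\noindent{\bf Outline of the paper}

\noindent Section \ref{sec.prel} fixes the class of solutions and lists the known results that we use. Result (A) is Theorem \ref{thm.reg} of Section \ref{sec.reg}. Section \ref{sec.sing} contains (B), the examples, and the exact ranges of $p$ for Lipschitz regularity and for continuity of the gradient, Corollary \ref{cor.tri}. Results (C) and (D) are proved in Sections \ref{sec.back} and \ref{sec.range}. The last section discusses what remains open.

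\medskip

\noindent{\bf Related work and origin of the methods}

\noindent The semigroup theory for \eqref{eq} is due to Maz\'on, Rossi and Toledo \cite{MRT} and to V\'azquez \cite{V16,V20}. Brasco, Lindgren and Str\"omqvist \cite{BLSt} proved H\"older continuity in space with every exponent below $\min\{1,sp/(p-1)\}$. As far as we know, this was the best exponent for the evolution when $\gamma\le1$. For measurable kernels see the H\"older estimate of Liao \cite{Liao} and the Harnack inequality of Prasad \cite{Pr2}. In the range $\gamma>1$, Jesus, Sobral and Urbano \cite{JSU} proved Lipschitz continuity, see also \cite{Pr1}, and \cite{GJS2} gives $C^{1,\alpha}$ regularity with an unspecified $\alpha>0$. The latter is the nonlocal version of the classical theory in \cite{DiB}. Result (A) identifies the optimal $\alpha$ near the end of that range.

The exponent $\gamma$ appeared first in the stationary theory. B\"ogelein, Duzaar, Liao, Molica Bisci and Servadei \cite{BDLMS}, improving on \cite{BLSch}, showed that the solutions of $\LL u=0$ are H\"older continuous with every exponent below $\min\{1,\gamma\}$. See \cite{BT,BS,Xiao} for Lipschitz bounds and equations with a right-hand side, and \cite{GJS1} for $C^{1,\alpha}$ regularity when $\gamma>1$. It is observed in \cite{GJS1} that the linearized operator formally ceases to have positive order at $p=2/(1-s)$.

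Our estimates use two-point maximum principles in the tradition of Ishii and Lions \cite{IL} and of Kiselev, Nazarov and Volberg \cite{KNV}; the method of \cite{IL} was brought to the operator $\LL$ in \cite{BT}. The lower bound in Subsection \ref{ssec.first} is modelled on the nonlinear maximum principle of Constantin and Vicol \cite{CV}. The idea of recovering ellipticity along rays from a point where the gradient is extremal comes from \cite{GJS1}. We turn it into a pointwise inequality whose constants do not degenerate as $\gamma\to1$. The splitting of Section \ref{sec.sing} is a pointwise form of Bony's paralinearization \cite{Bony}. The logarithmic Gronwall arguments are familiar from the Euler equations \cite{Yud,BKM}, and the use of a Riccati inequality to get a bound $C/t$ goes back to Aronson and B\'enilan \cite{AB}.

\medskip

\noindent{\sc Notations.} We put $q=p-2$, so that $sp=\gamma q$, and $K(k)=|k|^{-N-sp}$. For $0<\theta\le1$, $[f]_{\theta;B}$ is the supremum of $|f(x)-f(y)|/|x-y|^\theta$ over $x,y\in B$. For $1<\theta<2$ we put $[f]_{\theta;B}=[\nabla f]_{\theta-1;B}$. The set $B$ is omitted if it is $\ren$. The class $C^\gamma$ is defined by this seminorm, so it means Lipschitz when $\gamma=1$, and $C^\gamma_c(\Omega)$ consists of its members with compact support in $\Omega$. We write $a_\pm=\max\{\pm a,0\}$. Unless otherwise said, positive constants $c,C$ depend only on $N,s,p$, and $\approx$ means comparable up to such constants.

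\section{Preliminaries}\label{sec.prel}

$\bullet$ Let $\Omega\subset\ren$ be open and $I=(t_0,t_1]$. A {\sl bounded solution} in $\Omega\times I$ is a bounded function $u$ on $\ren\times I$, with $u\in C(I;L^1_{loc}(\ren))\cap L^p_{loc}(I;W^{s,p}_{loc}(\Omega))$, such that
$$
\iint u\,\varphi_t\,dxdt=\frac12\iiint\Phi(u(x,t)-u(y,t))\,(\varphi(x,t)-\varphi(y,t))\,K(x-y)\,dxdydt
$$
for all $\varphi\in C_c^\infty(\Omega\times(t_0,t_1))$. The norm $\|u\|_\infty$ is taken over $\ren\times I$. The class is invariant under translations, change of sign, and the scalings
\begin{equation}\label{scal}
u(x,t)\mapsto A^{-1}u(rx,A^{-q}r^{sp}t),\qquad A,r>0.
\end{equation}

\noindent$\bullet$ For Problems DP and CP, the operator $\LL$ is maximal monotone in $L^2(\Omega)$ and completely accretive. It generates an order preserving semigroup of strong solutions, contractive in all Lebesgue norms \cite{MRT,V16,V20}. The solutions with data in $L^1(\Omega)$ are bounded solutions in $\Omega\times(\tau,T]$ for all $0<\tau<T$. For Problem DP they lie below the Friendly Giant of \cite{V16}:
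\begin{equation}\label{giant}
|u(x,t)|\le t^{-1/q}F(x),
\end{equation}
where $F$ is bounded and depends only on $\Omega,s,p$.

\medskip

\noindent$\bullet$ We use three regularity results.

\smallskip

\noindent(R1) \cite[Theorem 1.2]{BLSt}. Let $sp<p-1$ and $0<\beta_0<sp/(p-1)$. A bounded solution is continuous in $\Omega\times I$, and it is $C^{\beta_0}$ in $x$ on compact subcylinders. The bound depends only on $N,s,p,\beta_0$, $\|u\|_\infty$ and the cylinders.

\smallskip

\noindent(R2) \cite[Theorem 1.4]{BLSch}. For the same exponents, a weak solution $u\in W^{s,p}_{loc}(\Omega)\cap L^\infty(\ren)$ of $\LL u=f\in L^\infty(\Omega)$ is locally $C^{\beta_0}$, with interior bounds in terms of $\|u\|_\infty$ and $\|f\|_\infty$.

\smallskip

\noindent(R3) \cite{GJS2}. If $\gamma>1$, the space gradient of a bounded solution exists and is continuous in $\Omega\times I$. We need only this qualitative fact, and only when $\gamma>1$.

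\smallskip

When $sp<p-1$ we fix $\beta_0<sp/(p-1)$ so close to $sp/(p-1)$ that
\begin{equation}\label{beta0}
1+\beta_0q>sp .
\end{equation}

\noindent$\bullet$ For real $a,b$ we have
\begin{equation}\label{Phi}
\Phi(a+b)-\Phi(a)=(q+1)\,b\int_0^1|a+\tau b|^q\,d\tau,
\end{equation}
and, by homogeneity and compactness, with constants depending only on $q$,
\begin{equation}\label{Phi2}
\int_0^1|a+\tau b|^q\,d\tau\approx\int_0^1|a+\tau b|^q\,\tau\,d\tau\approx(|a|+|b|)^q .
\end{equation}
For radial integrands, the substitution $\tau=L|k|^\gamma$ turns $K(k)\,dk$ into $CL^q\tau^{-q-1}d\tau$. In particular,
\begin{equation}\label{minint}
\int_{\ren}\min\{L|k|^\gamma,M\}^\nu K(k)\,dk=C_\nu\,L^qM^{\nu-q}\qquad\mbox{for }\nu>q .
\end{equation}

\noindent$\bullet$ The regularity in (R1) is not enough to evaluate $\LL u$ pointwise. The next lemma is a substitute.

\begin{lem}\label{lem.touch}
Let $sp<p-1$ and let $u$ be a bounded solution in $\Omega\times I$. Take $\bx,\by\in\Omega$ and $\bt\in I$, and put $h=\bx-\by$, $z(y,t)=u(y+h,t)-u(y,t)$. Assume that $\psi$ is smooth and $z\le\psi$ in $B_r(\by)\times(\bt-r,\bt\,]$, with equality at $(\by,\bt)$. Let
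$$
D(k)=\Phi\big(u(\bx,\bt)-u(\bx+k,\bt)\big)-\Phi\big(u(\by,\bt)-u(\by+k,\bt)\big).
$$
Then $DK$ is integrable and $\psi_t(\by,\bt)+\int DK\,dk\le0$.
\end{lem}

\begin{proof}
We may take $r$ small. Let $\tilde\psi=\psi+|y-\by|^2+(t-\bt)^2$. For small $\eta>0$, put $\varphi=(z-\tilde\psi+\eta)_+$ in the cylinder and $\varphi=0$ outside. Its support shrinks to $(\by,\bt)$ as $\eta\to0$, and $\iint\varphi>0$. We test with $\varphi$ the difference of the equations for $u(\cdot+h,\cdot)$ and $u$, up to time $\bt$. After the usual regularization in time, and dropping the term $\frac12\int\varphi^2(y,\bt)\,dy$, we get
$$
\iint\tilde\psi_t\,\varphi+\frac12\iiint\widetilde D(y,y',t)\,(\varphi(y,t)-\varphi(y',t))\,K(y-y')\le0 .
$$
Here $\widetilde D=\Phi(b+z(y,t)-z(y',t))-\Phi(b)$ with $b=u(y,t)-u(y',t)$. It is antisymmetric in $y,y'$, and $\widetilde D(\by,\by+k,\bt)=D(k)$.

Fix $\rho<r/2$. The pairs with $|y-y'|>\rho$ contribute $\iint\varphi\,\Gamma$, where $\Gamma(y,t)=\int_{|k|>\rho}\widetilde D(y,y+k,t)K(k)\,dk$ is continuous. Among the other pairs it suffices, by symmetry, to consider those with $\varphi(y,t)>\varphi(y',t)$. For them
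$$z(y,t)-z(y',t)\ge\tilde\psi(y,t)-\tilde\psi(y',t)\ge-C'|y-y'|,$$
so that $\widetilde D\ge-C'|y-y'|^{1+\beta_0q}$ by (R1) and \eqref{Phi}, with $C'$ independent of $\eta$ and $\rho$. These pairs therefore contribute at least $-C'\rho^{1+\beta_0q-sp}\iint\varphi$. Dividing by $\iint\varphi$ and letting $\eta\to0$ gives
$$
\psi_t(\by,\bt)+\int_{|k|>\rho}DK\,dk\le C'\rho^{1+\beta_0q-sp}.
$$
The contact condition gives in the same way $D(k)\ge-C'|k|^{1+\beta_0q}$ for small $k$. Hence $D_-K$ is integrable by \eqref{beta0}, and we may let $\rho\to0$.
\end{proof}

\section{The universal H\"older bound}\label{sec.reg}

This section is devoted to the following estimate.

\begin{thm}\label{thm.reg}
For every $N\ge1$ and $p>2$ there is $\alpha_0=\alpha_0(N,p)>0$ with the following property. Let $\gamma<1+\alpha_0$, and let $u$ be a bounded solution in $B_{8R}(x_0)\times(0,T]$. Then $u_t$ and $\LL u$ are continuous there, \eqref{eq} holds at every point, and
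\begin{equation}\label{est.loc}
[u(t)]_{\gamma;B_R(x_0)}\le C\big(t^{-1/(p-2)}+R^{-\gamma}\|u\|_\infty\big),\qquad0<t\le T,
\end{equation}
with $C=C(N,s,p)$. In particular, \eqref{univ} holds for all bounded solutions in $\ren\times(0,T]$. It also holds on each ball $B\Subset\Omega$ for all solutions of Problem DP with $L^1$ data, with $C=C(\Omega,B,s,p)$.
\end{thm}

We put $\beta=\min\{\gamma,1\}$ and $\mu=\min\{q,1\}$. The number $\alpha_0$ is chosen in Lemma \ref{lem.key}, subject to
\begin{equation}\label{alpha0}
(q+4)\,\alpha_0\le\mu/2 .
\end{equation}
Thus $\gamma<1+\alpha_0$ implies $sp<p-1$ and $\gamma<2$.

We localize by means of the weight $d^{\,m}$, where
$$
d(y,t)=t\,(1-|y|^2)\quad\mbox{on }\overline B_1\times[0,1],\qquad m=\frac{p+1}{q}>1 .
$$
If $d_0=d(\by,\bt)>0$ and $|k|\le d_0/4$, then $\by+k\in B_1$ and $d(\by+k,\bt)\ge d_0-2|k|$. Hence
\begin{equation}\label{weight}
\Big(\frac{d_0}{d(\by+k,\bt)}\Big)^m\le\min\Big\{2^m,\ 1+\frac{C|k|}{d_0}\Big\}.
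\end{equation}

\subsection{First differences}\label{ssec.first}

\begin{prop}\label{prop.first}
Let $sp<p-1$, and let $u$ be a bounded solution in $B_4\times(-1,1]$ with $|u|\le1$. Then $[u(1)]_{\beta;B_{1/2}}\le C$.
\end{prop}

\begin{proof}
For $\ve>0$ let
$$
L=\max\Big\{\frac{d(y,t)^m\,|u(x,t)-u(y,t)|}{(|x-y|+\ve)^\beta}:\ x\in\overline B_2,\ y\in\overline B_1,\ 0\le t\le1\Big\}.
$$
We must bound $L$ independently of $\ve$, so we may assume that it exceeds a large constant. Let the maximum be attained at $(\bx,\by,\bt)$, and put
$$
h=\bx-\by,\quad\xi=|h|+\ve,\quad d_0=d(\by,\bt),\quad\ell=Ld_0^{-m},\quad\omega=\ell\xi^\beta .
$$
We omit the time $\bt$ from now on. After a change of sign, $u(\bx)-u(\by)=\omega$. Since $\omega\le2$, we have $\xi\le2/\ell\le2d_0/L$.

\smallskip

\noindent$\bullet$ {\sl Upper bound.} Lemma \ref{lem.touch} applies with $\psi=L\xi^\beta d^{-m}$ and gives $\int DK\le m\omega/d_0$. With $b(k)=u(\by)-u(\by+k)$ we have
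$$
D(k)=\Phi\big(b(k)+\omega-z(\by+k)\big)-\Phi(b(k)).
$$
For $|k|\le d_0/4$, both arguments of $\Phi$ are bounded by $C|k|^{\beta_0}$, by (R1), and $\omega-z(\by+k)\ge-C\omega|k|/d_0$, by \eqref{weight}. So $D(k)\ge-C\omega d_0^{-1}|k|^{1+\beta_0q}$ there. Let $K_R(k)=\max\{|k|,R\}^{-N-sp}$. Since $0\le K-K_R\le K1_{B_R}$, condition \eqref{beta0} yields
\begin{equation}\label{upper}
\int DK_R\,dk\le\frac{C\omega}{d_0}\qquad\mbox{for }0<R\le d_0/4 .
\end{equation}

\noindent$\bullet$ {\sl Lower bound.} A translation in the first term of $D$ gives
$$
\int DK_R\,dk=\int\big[\Phi(b+\omega)-\Phi(b)\big]K_R(k-h)\,dk+\int\Phi(b)\big[K_R(k-h)-K_R(k)\big]dk .
$$
If $R\ge2\xi$, then $K_R(k-h)\approx K_R(k)$, and their difference is at most $C\xi K_R(k)/\max\{|k|,R\}$ in modulus. By \eqref{Phi} and \eqref{Phi2},
\begin{equation}\label{lower}
\int DK_R\,dk\ge\int(|b|+\omega)^q\Big[c_0\,\omega-\frac{C_0\,\xi\,|b|}{\max\{|k|,R\}}\Big]K_R\,dk .
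\end{equation}

\noindent$\bullet$ {\sl Choice of $R$.} Let $\delta=\min\{1/2,c_0/(2C_0)\}$ and $\lambda=\delta\omega/\xi$. The set $E=\{k:|b(k)|\ge\lambda|k|\}$ contains $h$. It lies in the closed ball of radius
$$2/\lambda=2\xi^{1-\beta}/(\delta\ell)\le 2d_0/(\delta L)\le d_0/8,$$
where $b$ is continuous, so it is compact. Define $R$ and $k_0\in E$ by
$$
\lambda R=\max_E|b|=|b(k_0)| .
$$
Since $|b(h)|=\omega$, we have $\xi/\delta\le R\le d_0/8$. Moreover $|k_0|\le R$, and $|b(k)|\le\lambda\max\{|k|,R\}$ for all $k$. With this $R$ the bracket in \eqref{lower} is at least $c_0\omega/2$.

As $\delta R/\xi\ge1$ and $\beta\le1$, we have $\ell(\delta R)^\beta=\omega(\delta R/\xi)^\beta\le\lambda R$. Let $|k-k_0|\le c_1\delta R$, where $2^mc_1^\beta=1/2$. The definition of $L$ and \eqref{weight} give
$$
|b(k)-b(k_0)|\le2^m\ell\big((c_1\delta R)^\beta+\xi^\beta\big)\le\tfrac12\lambda R+2^m\omega .
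$$
So $|b|+\omega\ge c\lambda R$ on a ball of radius $c_1\delta R$ contained in $B_{2R}$, and
$$
\int DK_R\,dk\ge c\,\omega\,(\lambda R)^qR^{-sp}=c\,\omega\,(\lambda R^{1-\gamma})^q .
$$
Now $\lambda R^{1-\gamma}\ge\delta\ell$. This follows from $R\ge\xi$ when $\gamma\le1$, and from $R\le1$, $\lambda=\delta\ell$ when $\gamma>1$. Comparing with \eqref{upper} we get $L^qd_0^{-mq}=\ell^q\le C/d_0$. Since $mq\ge1$ and $d_0\le1$, we conclude that $L\le C$.
\end{proof}

By scaling, every bounded solution is locally $C^\beta$ in $x$ when $sp<p-1$, locally uniformly in time. Since $\beta(p-1)>sp$, the integral defining $\LL u$ converges absolutely and is continuous in $(x,t)$. Hence $u_t=-\LL u$ holds classically.

\subsection{An inequality at an extremal pair for the gradient}

Let now $\gamma=1+\alpha$ with $\alpha>0$, so that $K(k)=|k|^{-N-q-\alpha q}$. Given a continuously differentiable function $u$, two points $\bx,\by$ and a unit vector $e$, we write
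\begin{equation}\label{aA}
\begin{array}{ll}
a_1(k)=|u(\bx+k)-u(\bx)|^q,\quad&A_1(k)=e\cdot(\nabla u(\bx)-\nabla u(\bx+k)),\\[4pt]
a_2(k)=|u(\by+k)-u(\by)|^q,&A_2(k)=e\cdot(\nabla u(\by+k)-\nabla u(\by)).
\end{array}
\end{equation}
Formally, $\partial_e\LL u(\bx)-\partial_e\LL u(\by)=(q+1)\int(a_1A_1+a_2A_2)K\,dk$. The difficulty is that $a_1$ and $a_2$ are different, and that both may vanish.

\begin{lem}\label{lem.key}
There are $\alpha_0,c_*>0$, depending only on $N$ and $p$, such that the following holds for $0<\alpha<\alpha_0$. Let $|\bx-\by|\le1$, $\nabla u(\bx)-\nabla u(\by)=e$, $\varrho\ge2$, and assume that
\begin{equation}\label{H}
|\nabla u(\bx+k)-\nabla u(\by)|,\ \ |\nabla u(\by+k)-\nabla u(\bx)|\ \le\ (1+|k|)^{2\alpha}\qquad\mbox{for }|k|\le2\varrho .
\end{equation}
Then, for every measurable $\chi$ with $1_{B_2}\le\chi\le1_{B_\varrho}$,
$$
\int\big[a_1A_1+a_2A_2+a_1(A_1+A_2)_-\big]\chi K\,dk\ge c_* .
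$$
\end{lem}

\begin{proof}
We assume \eqref{alpha0}. The constants in this proof depend only on $N$ and $p$. Put $W_1=\nabla u(\bx+k)-\nabla u(\bx)$ and $W_2=\nabla u(\by+k)-\nabla u(\by)$. Hypothesis \eqref{H} bounds $|e+W_1|$ and $|e-W_2|$. Expanding the squares we get
\begin{equation}\label{convex}
A_i\ge\tfrac12|W_i|^2-E,\qquad E(k):=\tfrac12\big((1+|k|)^{4\alpha}-1\big)\le2\alpha(1+|k|)^{4\alpha}\log(1+|k|).
\end{equation}

\noindent$\bullet$ {\sl The loss is of order $\alpha$.} Let $G=1+|\nabla u(\by)|$. If $x$ is on the segment $[\by,\bx]$ and $|k|\le\varrho$, then $|\nabla u(x+k)-\nabla u(\by)|\le(2+|k|)^{2\alpha}$. Integrating along $k$, and along $[\by,\bx]$, we get respectively
$$
a_i^{1/q}\le G|k|(2+|k|)^{2\alpha},\qquad|a_1^{1/q}-a_2^{1/q}|\le2(2+|k|)^{2\alpha}.
$$
We have $|X^q-Y^q|\le CM^{q-\mu}|X-Y|^\mu$ for $0\le X,Y\le M$. It follows that $|a_1-a_2|\le CG^q|k|^{q+2\alpha q-\mu}$ for $2\le|k|\le\varrho$. In this region we use $A_i\ge-E$ to write
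$$
a_1A_1+a_2A_2\ge\min\{a_1,a_2\}(A_1+A_2)-|a_1-a_2|E\ge-a_1(A_1+A_2)_--|a_1-a_2|E .
$$
In $B_2$ we use \eqref{convex} and $K\ge\frac12|k|^{-N-q}$. By \eqref{alpha0},
\begin{align*}
\int_{B_2}&(a_1+a_2)EK\,dk+\int_{B_\varrho\setminus B_2}|a_1-a_2|EK\,dk\\
&\le C\alpha G^q\Big(\int_0^2r^{-\alpha q}\,dr+\int_2^\infty r^{(q+4)\alpha-\mu-1}\log(1+r)\,dr\Big)\le C\alpha G^q .
\end{align*}
So the integral of the statement is well defined in $(-\infty,\infty]$, and it is at least
\begin{equation}\label{gainloss}
\tfrac14(J_1+J_2)-C\alpha G^q,\qquad J_i=\int_{B_2}a_i|W_i|^2|k|^{-N-q}\,dk .
\end{equation}

\noindent$\bullet$ {\sl The gain controls the distance to the tangent planes.} Fix a unit vector $\nu$, and let
$$\phi(r)=\frac{u(\bx+r\nu)-u(\bx)}r,\qquad P=\phi(0+)=\nu\cdot\nabla u(\bx).$$
Then $\nu\cdot W_1(r\nu)=r\phi'+(\phi-P)$, and therefore $|W_1(r\nu)|^2\ge4r\phi'(\phi-P)$. For every $\rho\le2$ we obtain, using \eqref{Phi2},
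\begin{align*}
\int_0^2|\phi|^q|W_1(r\nu)|^2\frac{dr}r&\ge\int_0^\rho|\phi|^q|W_1(r\nu)|^2\frac{dr}r\ge4\int_P^{\phi(\rho)}|\tau|^q(\tau-P)\,d\tau\\
&\ge c\,\big(|P|+|\phi(\rho)-P|\big)^q\,|\phi(\rho)-P|^2 .
\end{align*}
The integral of the left-hand side over the unit sphere is $J_1$. Let $T_1,T_2$ be the first order Taylor polynomials of $u$ at $\bx$ and $\by$. We multiply by $\rho^{N+q+1}$ and integrate in $\rho$ and $\nu$, to get
$$
J_1\ge c\int_{B_2(\bx)}\big(|\nabla u(\bx)\cdot(x-\bx)|+|u-T_1|\big)^q\,|u-T_1|^2\,dx .
$$
The same holds for $J_2$, with $\by$ and $T_2$.

\smallskip

\noindent$\bullet$ {\sl The two planes are far apart.} Both balls of integration contain $B=B_1(\by)$. An affine function with gradient $w$ has modulus at least $\eta|w|$ outside a subset of $B$ of measure at most $C\eta$. Since $\nabla(T_1-T_2)=e$, there is $\eta=\eta(N)>0$ such that, on half of $B$ in measure,
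$$
|T_1-T_2|\ge\eta,\quad|\nabla u(\bx)\cdot(x-\bx)|\ge\eta|\nabla u(\bx)|,\quad|\nabla u(\by)\cdot(x-\by)|\ge\eta|\nabla u(\by)| .
$$
At each of these points $|u-T_i|\ge\eta/2$ for some $i$. The corresponding integrand is at least $cG^q$, because $1+|\nabla u(\bx)|\ge G/2$. Hence $J_1+J_2\ge cG^q$. Since $G\ge1$, the lemma follows from \eqref{gainloss} if $\alpha_0$ is small.
\end{proof}

\subsection{The gradient estimate}

\begin{prop}\label{prop.grad}
Let $\gamma=1+\alpha$ with $0<\alpha<\alpha_0$, and let $u$ be a bounded solution in $B_4\times(-1,1]$ with $|u|\le1$. Then $[\nabla u(1)]_{\alpha;B_{1/2}}\le C$.
\end{prop}

\begin{proof}
By Proposition \ref{prop.first} and scaling, $|\nabla u|\le C$ in $B_3\times[0,1]$, and $\nabla u$ is continuous by (R3). Let
$$
L=\max\Big\{\frac{d(y,t)^m\,|\nabla u(x,t)-\nabla u(y,t)|}{(|x-y|+\ve)^\alpha}:\ x\in\overline B_2,\ y\in\overline B_1,\ 0\le t\le1\Big\}
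$$
be attained at $(\bx,\by,\bt)$, and assume again that $L$ is large. Define $\xi,d_0,\ell$ as before, and put $\omega=\ell\xi^\alpha$. At time $\bt$ we have $\nabla u(\bx)-\nabla u(\by)=\omega e$ with $|e|=1$. Since $\omega\le C$, we get $\xi\le Cd_0/L$.

\smallskip

\noindent$\bullet$ {\sl The far part.} Let $\chi(k)=\chi_0(k/d_0)$, where $\chi_0$ is a fixed smooth radial function with $1_{B_{1/16}}\le\chi_0\le1_{B_{1/8}}$. Put $K^*=(1-\chi)K$ and
$$
Z(x,t)=\int\Phi(u(x,t)-u(y,t))K^*(x-y)\,dy .
$$
This function has the continuous gradient
$$
\nabla Z(x)=(q+1)\nabla u(x)\int|u(x)-u(y)|^qK^*(x-y)\,dy+\int\Phi(u(x)-u(y))\nabla K^*(x-y)\,dy .
$$
We have $\|K^*\|_{W^{2,1}}\le Cd_0^{-sp-2}\le Cd_0^{-p-1}$ and $\xi^\mu\le\xi^\alpha\le\omega$. Hence
\begin{equation}\label{farpart}
|\nabla Z(\bx,\bt)-\nabla Z(\by,\bt)|\le Cd_0^{-p-1}(\omega+\xi^\mu)\le C\omega\,d_0^{-p-1}.
\end{equation}

\noindent$\bullet$ {\sl The equation at the maximum.} Let $v^\eta(x,t)=(u(x+\eta e,t)-u(x,t))/\eta$, and let $Z^\eta$ be the same quotient for $Z$. As \eqref{eq} holds pointwise, formula \eqref{Phi} gives
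\begin{equation}\label{quot}
\partial_tv^\eta(x,t)+(q+1)\int a^\eta(x,k,t)\big(v^\eta(x,t)-v^\eta(x+k,t)\big)\chi K\,dk+Z^\eta(x,t)=0,
\end{equation}
where $0\le a^\eta\le C|k|^q$. As $\eta\to0$ we have $a^\eta\to|u(x+k,t)-u(x,t)|^q$, $v^\eta\to\partial_eu$ and $Z^\eta\to\partial_eZ$, locally uniformly. Consider
$$
\Psi(x,y,t)=L\,d(y,t)^{-m}(|x-y|+\ve)^\alpha+|x-\bx|^2+|y-\by|^2+(t-\bt)^2
$$
on the set $|x-\bx|,|y-\by|\le d_0/4$, $\bt/2\le t\le\bt$. On this set $\partial_eu(x,t)-\partial_eu(y,t)-\Psi$ has a strict maximum at $(\bx,\by,\bt)$. So $v^\eta(x,t)-v^\eta(y,t)-\Psi$ has maximum points $(x_\eta,y_\eta,t_\eta)$ converging to $(\bx,\by,\bt)$, and its time derivative is nonnegative at them. Moving $x$ and $y$ separately, we find for small $\eta$ and $|k|\le d_0/8$ that
$$
v^\eta(x_\eta,t_\eta)-v^\eta(x_\eta+k,t_\eta)\ge-C'|k|,\qquad v^\eta(y_\eta+k,t_\eta)-v^\eta(y_\eta,t_\eta)\ge-C'|k|,
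$$
where $C'$ is the Lipschitz constant of $\Psi$. We subtract \eqref{quot} at $y_\eta$ from \eqref{quot} at $x_\eta$. Since $|k|^{q+1}\chi K$ is integrable, Fatou's lemma applies as $\eta\to0$. With the notation \eqref{aA} at time $\bt$, and using \eqref{farpart}, we obtain
$$
(q+1)\int(a_1A_1+a_2A_2)\chi K\,dk\le|\Psi_t(\bx,\by,\bt)|+C\omega d_0^{-p-1}\le C\omega d_0^{-p-1}.
$$
Moreover, by \eqref{weight},
$$A_1+A_2=\omega-e\cdot(\nabla u(\bx+k)-\nabla u(\by+k))\ge-C\omega|k|/d_0,$$
and $a_1\le C|k|^q$. Therefore
\begin{equation}\label{upper2}
\int\big[a_1A_1+a_2A_2+a_1(A_1+A_2)_-\big]\chi K\,dk\le C\omega\,d_0^{-p-1}.
\end{equation}

\noindent$\bullet$ {\sl Conclusion.} For $|k|\le d_0/4$, the definition of $L$ and \eqref{weight} show that $|\nabla u(\bx+k)-\nabla u(\by)|$ and $|\nabla u(\by+k)-\nabla u(\bx)|$ are at most
$$
\omega\,(1+C|k|/d_0)\,(1+|k|/\xi)^\alpha .
$$
If $L$ is large, so is $d_0/\xi$. Then $1+Cr/d_0\le(1+r/\xi)^\alpha$ holds for $r=d_0$, and by concavity for all $0\le r\le d_0$. So the function $u(\xi x,\bt)/(\omega\xi)$ satisfies the hypotheses of Lemma \ref{lem.key} at the points $\bx/\xi$, $\by/\xi$, with $\varrho=d_0/(8\xi)$ and the cutoff $\chi(\xi\,\cdot)$. Scaling back, the left-hand side of \eqref{upper2} is at least $c_*\omega^{q+1}\xi^{-\alpha q}=c_*\omega\ell^q$. Since $\ell^q=L^qd_0^{-p-1}$, we conclude that $L\le C$.
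\end{proof}

\subsection{End of the proof. Bounds up to the initial time}

\noindent{\sl Proof of Theorem \ref{thm.reg}.} Let $r=2R$ and $A=\max\{\|u\|_\infty,(2r^{sp}/t)^{1/q}\}$. The function
$$
\tilde u(x,\tau)=A^{-1}u\big(x_0+rx,\ t+A^{-q}r^{sp}(\tau-1)\big)
$$
is a solution in $B_4\times(-1,1]$ with $|\tilde u|\le1$. Proposition \ref{prop.first} or \ref{prop.grad} gives $[u(t)]_{\gamma;B_R(x_0)}\le CAr^{-\gamma}$, which implies \eqref{est.loc}. In the whole space we let $R\to\infty$. For Problem DP we apply \eqref{est.loc} on the time interval $(t/2,t]$, use \eqref{giant}, and cover $B$ by small balls. \qed

\medskip

For the examples we need the estimate down to $t=0$.

\begin{lem}\label{lem.init}
Let $\gamma<1+\alpha_0$, and let $u$ solve Problem DP or CP with datum $u_0\in C_c^\gamma(\Omega)$. Then $u$ is continuous in $\Omega\times[0,\infty)$, and $\sup_{0\le t\le T}[u(t)]_{\gamma;B}<\infty$ for all $T>0$ and all balls $B\Subset\Omega$.
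\end{lem}

\begin{proof}
Here the constants may depend on $u_0$ and on the balls. We have $\LL u_0\in L^2\cap L^\infty$, so accretivity in $L^\infty$ gives $\|u_t\|_{L^\infty(\Omega)}\le\|\LL u_0\|_\infty$ for a.e.\ $t>0$. By (R2), the conclusions of (R1) hold up to $t=0$. By scaling, covering and Theorem \ref{thm.reg}, we may assume that $B_4\Subset\Omega$, $|u|\le1$, $B=B_{1/2}$ and $T=1$.

We repeat the proof of Proposition \ref{prop.first} with the weight $d=1-|y|^2$. If the maximum occurs at $\bt=0$, then $L$ is bounded in terms of $u_0$. If $\bt>0$, nothing changes. This gives local $C^\beta$ bounds up to $t=0$.

When $\gamma=1+\alpha>1$ we repeat the proof of Proposition \ref{prop.grad} in the same way. For this we must check that $\nabla u$ is continuous at $t=0$. Write \eqref{quot} with $\chi=\chi_0$ and any unit vector $e$. Near $\overline B_2$, the functions $v^\eta$ and $Z^\eta$ are bounded uniformly in $\eta$, and $v^\eta(\cdot,0)$ is uniformly $C^\alpha$. Given $x_0\in\overline B_2$ and $\delta>0$, we compare $v^\eta$ in $\overline B_{1/2}(x_0)\times[0,1]$ with
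$$
v^\eta(x_0,0)+\delta+M_1|x-x_0|+M_2t .
$$
If $M_1=M_1(\delta)$ is large, this function is strictly above $v^\eta$ for $t=0$ and for $|x-x_0|\ge1/4$. At a first contact point, \eqref{quot} would give $M_2\le C(1+M_1)$. So there is no contact if $M_2=M_2(\delta)$ is large. Letting $\eta\to0$ and varying $e$, we get $|\nabla u(x_0,t)-\nabla u_0(x_0)|\le\delta+M_2t$, uniformly in $x_0$.
\end{proof}

\section{Persistence of singularities. Sharpness}\label{sec.sing}

We now show that nothing is gained beyond Theorem \ref{thm.reg}.

\begin{thm}\label{thm.frozen}
Let $p>2/(1-s)$, let $u$ be a bounded solution in $\Omega\times(0,T]$, and let $x_0\in\Omega$ and $\gamma<\theta\le1$. Each of the following properties holds either for all $t\in(0,T]$ or for none:

{\rm(a)} $u(x,t)-u(x_0,t)=O(|x-x_0|^\theta)$ as $x\to x_0$;

{\rm(b)} $u(\cdot,t)$ is differentiable at $x_0$.

\noindent If $u$ solves Problem DP or CP with $u_0\in C_c^\gamma(\Omega)$, the same is true on $[0,T]$.
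\end{thm}

As an example, take $u_0(x)=\zeta(x)\sum_{j\ge0}2^{-j\gamma}(1+\cos(2^j\pi x_1))$ with $0\le\zeta\in C_c^\infty(\Omega)$. By Hardy's theorem \cite{Hardy}, the sum is $C^\gamma$ and has no larger H\"older exponent at any point. So for every $t>0$ the solution has exact exponent $\gamma$ at every point of $\{\zeta>0\}$.

\begin{thm}\label{thm.sharp}
Let $\gamma<1+\alpha_0$ and $T>0$, and let $\Omega$ be $\ren$ or a ball centred at $0$. There are a nonnegative $u_0\in C_c^\gamma(\Omega)$, points $x_j\to0$, nonzero vectors $h_j\to0$ and $c>0$ such that the solution of Problem CP or DP satisfies
$$
|u(x_j+h_j,t)+u(x_j-h_j,t)-2u(x_j,t)|\ge c\,|h_j|^\gamma\qquad\mbox{for all $j$ and all }0\le t\le T .
$$
\end{thm}

This solution is not Lipschitz near $0$ if $\gamma<1$, and it is not continuously differentiable near $0$ if $\gamma=1$. Together with Theorem \ref{thm.reg} and (R3), this gives

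\begin{cor}\label{cor.tri}
Let $p>2$ and $0<s<1$. All bounded solutions are locally Lipschitz in space if and only if $p\le2/(1-s)$. All of them are continuously differentiable in space if and only if $p<2/(1-s)$.
\end{cor}

\subsection{The increments of $\LL u$}

Let $u$ be a bounded function on $\ren$ which is $C^\gamma$ in $B_{4r}$, and put $f=u-u(0)$. For $|x|\le r$ we have, by \eqref{Phi},
\begin{equation}\label{split}
\LL u(x)-\LL u(0)=\NN(x)+\kappa(x)f(x)+\FF(x),
\end{equation}
where
\begin{align*}
\NN(x)&=\int_{|y|<2r}\Phi(f(x)-f(y))K(y-x)\,dy+\int_{|y|<2r}\Phi(f(y))K(y)\,dy,\\
\kappa(x)&=(q+1)\int_{|y|>2r}\int_0^1|\tau f(x)-f(y)|^q\,d\tau\,K(y-x)\,dy,\\
\FF(x)&=\int_{|y|>2r}\Phi(f(y))\big[K(y)-K(y-x)\big]dy .
\end{align*}
The coefficient $\kappa$ is the rate at which the larger scales damp the increment $f(x)$. By \eqref{Phi2},
\begin{equation}\label{kappa}
\kappa(x)\approx\int_{|y|>2r}(|f(x)|+|f(y)|)^qK(y)\,dy .
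\end{equation}
We put
$$
g(\rho)=\sup_{|y|\le\rho}|f(y)|,\qquad\Sigma(r)=\int_r^\infty g(\rho)^q\rho^{-sp-1}\,d\rho .
$$

\begin{lem}\label{lem.incr}
Let $\gamma<1+\alpha_0$, $[u]_{\gamma;B_{4r}}\le L$ and $g(4r)\le L(4r)^\gamma$. Then, for $|x|\le r$,
\begin{align}
|\LL u(x)-\LL u(0)|&\le C\big(L^q+\Sigma(r)\big)\sup_{\rho\ge r}\,(r/\rho)\,g(\rho),\label{incr1}\\
|\LL u(x)+\LL u(-x)-2\LL u(0)|&\le C\big(L^q+\Sigma(r)\big)\sup_{\rho\ge r}\,(r/\rho)^2g(\rho).\label{incr2}
\end{align}
\end{lem}

\begin{proof}
We claim that $|\NN(x)|\le CL^qg_0$, where $g_0=g(4r)$. We may assume that $g_0>0$. For $\gamma\le1$ the claim is \eqref{minint} with $\nu=q+1$. For $\gamma>1$, let $\rho_0=\frac12(g_0/L)^{1/\gamma}\le2r$. Taylor's formula gives $\rho_0|\nabla f|\le2g_0+L\rho_0^\gamma\le3g_0$ in $B_{2r}$. Hence $|f(y)-f(y')|\le3g_0\min\{|y-y'|/\rho_0,1\}$ there. As $sp<q+1$, we get $|\NN|\le Cg_0^{q+1}\rho_0^{-sp}=CL^qg_0$.

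Next, $|\kappa(x)f(x)|\le C\Sigma(r)g(r)$ by \eqref{kappa}. Finally, for $|y|>2r$,
$$
|K(y)-K(y-x)|\le C\frac r{|y|}K(y),\qquad|2K(y)-K(y-x)-K(y+x)|\le C\frac{r^2}{|y|^2}K(y).
$$
These give the required bounds for $\FF(x)$ and for $\FF(x)+\FF(-x)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.frozen}}

Take $x_0=0$, and let $J$ be a compact time interval, which may contain $0$ in the case of data in $C_c^\gamma(\Omega)$. By Theorem \ref{thm.reg} or Lemma \ref{lem.init}, there are $L,r_0>0$ such that
\begin{equation}\label{apriori}
[u(t)]_{\gamma;B_{4r_0}}\le L,\qquad g(\rho,t)\le L\min\{\rho^\gamma,1\}\qquad\mbox{for all }\rho>0,\ t\in J .
\end{equation}
In this subsection the constants may also depend on $L,r_0,\theta$ and $J$.

\smallskip

\noindent$\bullet$ {\sl Property} (a). For $0<\ve<r_0$ let
$$
H(t)=\max\Big\{3+Lr_0^{-\theta},\ \sup_{\ve\le r\le r_0}r^{-\theta}g(r,t)\Big\}.
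$$
This function is Lipschitz on $J$, and $g(\rho,t)\le H(t)\rho^\theta$ for all $\rho\ge\ve$. For $r\ge\ve$ we get
$$
\Sigma(r)\le\int_0^\infty\min\{H\rho^\theta,L\rho^\gamma,L\}^q\rho^{-\gamma q-1}\,d\rho\le C\log H,
$$
by splitting the integral at $\rho=H^{-1/(\theta-\gamma)}$ and $\rho=1$. Since $\theta\le1$, estimate \eqref{incr1} gives $|f_t(x,t)|\le Cr^\theta H\log H$ for $|x|\le r$ and $\ve\le r\le r_0$. Hence $|H'|\le CH\log H$, and
\begin{equation}\label{loglog}
\log H(t)\le\exp(C|t-t_0|)\,\log H(t_0)\qquad\mbox{for all }t,t_0\in J .
\end{equation}
If (a) holds at $t_0$, then $H(t_0)$ is bounded as $\ve\to0$. So (a) holds uniformly on $J$.

\smallskip

\noindent$\bullet$ {\sl Property} (b). Assume that it holds at $t_0\in J$. By the case $\theta=1$, we have $|f(y,t)|\le C\min\{|y|,1\}$ on $J$, with a constant that now depends on $u$. Since $q>sp$, the integrals
$$
S(t)=(q+1)\int|f(y,t)|^qK(y)\,dy,\qquad V(t)=\int\Phi(f(y,t))\nabla K(y)\,dy
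$$
converge absolutely and are continuous on $J$. By dominated convergence, for each $t$, as $r\to0$ and uniformly for $|x|\le r$,
$$
\kappa(x)=S+o(1),\qquad\FF(x)=V\cdot x+o(r).
$$
Let $P(t)$ solve $P'+SP+V=0$ with $P(t_0)=\nabla u(0,t_0)$. Put
$$
w(x,t)=f(x,t)-P(t)\cdot x,\qquad Y(t)=\limsup_{r\to0}\ r^{-1}\sup_{B_r}|w(\cdot,t)| .
$$
The function $Y$ is bounded, and $Y(t_0)=0$. For small $r$ and $y,y'\in B_{2r}$ we have
$$
|f(y)-f(y')|\le C|y-y'|+\min\Big\{C|y-y'|^\gamma,\ 2\sup_{B_{2r}}|w|\Big\}.
$$
So \eqref{minint} gives $|\NN|\le Cr^{q+1-sp}+C\sup_{B_{2r}}|w|$, and the first term is $o(r)$. By \eqref{split},
$$
w_t=-\NN-Sw+o(r)\qquad\mbox{in }B_r .
$$
Thus $\limsup_{r\to0}r^{-1}\sup_{B_r}|w_t|\le CY(t)$. Also, $|w_t|\le Cr$ in $B_r$ uniformly on $J$, by \eqref{incr1}. Fatou's lemma then gives $Y(t)\le C\,|\int_{t_0}^tY|$, and therefore $Y\equiv0$. This says that $u(\cdot,t)$ is differentiable at $0$, with gradient $P(t)$. \qed

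\subsection{Proof of Theorem \ref{thm.sharp}}

Let $\rho_j=4^{-j}$, $r_j=\rho_j^{2/\gamma}$, $x_j=\rho_je_1$ and $h_j=r_je_1$, where $e_1$ is the first coordinate vector. We only use indices so large that $r_j\le\rho_j/4$ and $B_{4\rho_j}\Subset\Omega$; this is possible since $\gamma<2$. Take an even function $0\le\phi\in C_c^\infty(B_1)$ with $\phi(0)=1$, and put
$$
u_0(x)=\sum_jr_j^\gamma\Big[\phi\Big(\frac{x-x_j}{r_j}\Big)+\phi\Big(\frac{x+x_j}{r_j}\Big)\Big].
$$
The terms have disjoint supports and the same $C^\gamma$ seminorm, so $u_0\in C_c^\gamma(\Omega)$. Moreover, $u_0$ is even and $0\le u_0(x)\le C|x|^2$.

The solution is even by uniqueness. Lemma \ref{lem.init} gives \eqref{apriori} on $J=[0,1]$; when $\gamma>1$ we use here that $\nabla u(0,t)=0$. Since $\LL u$ is even, \eqref{incr2} bounds $\LL u(x)-\LL u(0)$. Using it instead of \eqref{incr1}, the proof of \eqref{loglog} works with $\theta=2$. Therefore
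$$
|u(x,t)-u(0,t)|\le C|x|^2\qquad\mbox{for all }x\in\ren,\ 0\le t\le1 .
$$

We now apply Lemma \ref{lem.incr} with centre $x_j$ and radius $r_j$. For this centre the last estimate and $\rho_j^2=r_j^\gamma$ give $g(\rho,t)\le C\min\{r_j^\gamma+\rho^2,1\}$. Hence, uniformly in $j$,
$$
g(4r_j,t)\le Cr_j^\gamma,\qquad\Sigma(r_j)\le C,\qquad\sup_{\rho\ge r_j}(r_j/\rho)^2g(\rho,t)\le Cr_j^\gamma .
$$
Let $\Delta_j(t)$ be the second difference in the statement. By \eqref{incr2}, $|\Delta_j'(t)|\le Cr_j^\gamma$, while $\Delta_j(0)=-2r_j^\gamma$. So $\Delta_j(t)\le-r_j^\gamma$ on an interval $[0,t_*]$ that does not depend on $j$. To reach the time $T$, replace $u$ by $\lambda u(x,\lambda^qt)$ with $\lambda^q=t_*/T$. \qed

\section{Backward uniqueness}\label{sec.back}

Here it is essential that \eqref{univ} holds with the exact exponent $\gamma$. It makes $\LL$ a log-Lipschitz vector field along the solutions.

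\begin{thm}\label{thm.back}
Let $p\ge2/(1-s)$. Let $u,v$ be bounded solutions in $\ren\times(0,T]$, and let $M>0$ satisfy $\|u\|_\infty+\|v\|_\infty\le M$. Then
$$
\frac{\|u(t)-v(t)\|_\infty}{3M}\le\Big(\frac{\|u(T)-v(T)\|_\infty}{3M}\Big)^{(t/T)^{C}},\qquad0<t\le T,
$$
with $C=C(N,s,p)$. In particular, $u(T)=v(T)$ implies $u\equiv v$, and the semigroup of Problem CP is injective on $L^1(\ren)$.
\end{thm}

\begin{proof}
By \eqref{univ}, $[u(t)]_\gamma$ and $[v(t)]_\gamma$ are at most $L=Ct^{-1/q}$. By \eqref{minint}, $u_t$ and $v_t$ are bounded by $CM/t$. So $\delta(t)=\|u(t)-v(t)\|_\infty\le M$ is locally Lipschitz. Where $\delta>0$, formula \eqref{Phi} and the substitution $\tau=L|k|^\gamma$ give
$$
\|\LL u-\LL v\|_\infty\le CL^q\int_0^\infty\min\{\tau,M\}^q\min\{\tau,\delta\}\,\tau^{-q-1}\,d\tau\le\frac Ct\,\delta\log\frac{3M}\delta .
$$
Thus $Y=\log(3M/\delta)$ satisfies $|Y'|\le CY/t$ as long as it is finite. If $\delta(t)>0$, it follows that $Y$ stays finite on $[t,T]$, and $Y(T)\le(T/t)^CY(t)$. This is the stated inequality.

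For $L^1$ data we apply it on $(\tau,T]$ for each $\tau>0$, and use the continuity in $L^1$ at $t=0$.
\end{proof}

\section{The range of the semigroup}\label{sec.range}

If $[f]_\gamma$ is finite, each dyadic scale makes a bounded contribution to the integral \eqref{Lambda}. We now prove that, for a solution, even the sum over all scales is bounded. The reason is that every scale is damped by all the larger ones.

\begin{thm}\label{thm.range}
Let $p>2/(1-s)$ and $p\ge3$. There are $c,C>0$, depending only on $N,s,p$, such that:

\smallskip

\noindent{\rm(i)} Every bounded solution in $\ren\times(0,T]$ satisfies $\Lambda(u(t))\le C/t$.

\smallskip

\noindent{\rm(ii)} If $f$ is bounded and continuous and $\Lambda(f)\le c/T$, there is exactly one bounded solution in $\ren\times(0,T]$ with $u(T)=f$.

\smallskip

\noindent{\rm(iii)} Any two bounded solutions in $\ren\times(0,T]$ satisfy, for $1\le r\le\infty$ and $0<t\le T$,
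$$
\|u(t)-v(t)\|_{L^r(\ren)}\le(T/t)^C\,\|u(T)-v(T)\|_{L^r(\ren)} .
$$
\end{thm}

In this section $\gamma<1$ and $q\ge1$. We use the splitting \eqref{split} with $r=|x|$, and the seminorms
$$
\|f\|_{(\ve)}=\Big(\int_{|x|>\ve}|f|^qK\,dx\Big)^{1/q}.
$$

\subsection{The remainders}

\begin{lem}\label{lem.rem}
Let $f$ be bounded, with $f(0)=0$ and $[f]_\gamma\le L$. Then, for every $\ve>0$,
$$
\|\NN\|_{(\ve)}+\|\FF\|_{(\ve)}\le CL^q\big(\|f\|_{(\ve)}+L\big).
$$
\end{lem}

\begin{proof}
For $j\in\mathbb Z$ let $r_j=2^j\ve$, $U_j=\{r_{j-1}<|x|\le r_j\}$ and
$$
b_j=\Big(r_j^{-N-sp}\int_{B_{r_j}}|f|^q\,dx\Big)^{1/q}.
$$
Then $b_j\le CL$ for all $j$, and $\sum_{j\ge0}b_j^q\le C(\|f\|_{(\ve)}^q+L^q)$ by Fubini's theorem. Write $\NN=\NN_1+\NN_2$, according to the two integrals in its definition.

We have $|\Phi(f(y))|K(y)\le L^q|f(y)||y|^{-N}$, and $\int_{U_i}|f||y|^{-N}dy\le Cb_ir_i^\gamma$ by H\"older's inequality. So for $x\in U_j$,
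$$
|\NN_2(x)|+|\FF(x)|\le CL^q\Big(\sum_{i\le j+1}b_ir_i^\gamma+\sum_{i\ge j}\frac{r_j}{r_i}\,b_ir_i^\gamma\Big)\le CL^qr_j^\gamma\,\tilde b_j,
$$
where $\tilde b_j=\sum_i2^{-\nu|i-j|}b_i$ and $\nu=\min\{\gamma,1-\gamma\}>0$.

To treat $\NN_1$, let $B=B_{r_{j+1}}$ and $Q(x)=\int_B|f(x)-f(y)|^{2q}K(x-y)\,dy$. For $x\in U_j$ and $\rho>0$, we use the bound on $[f]_\gamma$ where $|x-y|<\rho$, and H\"older's inequality elsewhere. This gives
$$
|\NN_1(x)|\le CL^{q+1}\rho^\gamma+C\,Q(x)^{\frac{q+1}{2q}}\rho^{-\frac{\gamma(q-1)}2}.
$$
The choice $\rho^\gamma=Q^{1/q}L^{-2}$ yields $|\NN_1|\le CL^{q-1}Q^{1/q}$, which is trivially true if $Q=0$. By symmetry in $x,y$, and \eqref{minint} with exponent $2q$,
$$
\int_BQ\,dx\le2\int_B\int\min\{L|k|^\gamma,2|f(x)|\}^{2q}K(k)\,dk\,dx=CL^q\int_B|f|^q\,dx .
$$
Altogether,
$$\int_{U_j}(|\NN|+|\FF|)^qK\,dx\le C(L^q\tilde b_j)^q .$$
We sum over $j\ge1$. The part of $\tilde b_j$ with $i\ge0$ is controlled by Young's inequality for sequences, and the part with $i<0$ is at most $CL2^{-\nu j}$.
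\end{proof}

\subsection{A Riccati inequality. Proof of (i)}

Fix $x_0\in\ren$ and $\ve>0$. Let $f(x,t)=u(x_0+x,t)-u(x_0,t)$ and $X(t)=\|f(t)\|_{(\ve)}^q$. By \eqref{univ} we may take $L^q=C/t$. The function $X$ is locally Lipschitz, since $f$ and $f_t$ are bounded for $t$ away from $0$. The equation reads $f_t=-\kappa f-\NN-\FF$. So H\"older's inequality and Lemma \ref{lem.rem} give, for a.e.\ $t$,
$$
X'\le-q\int_{|x|>\ve}\kappa|f|^qK\,dx+CX^{1-1/q}L^q\big(X^{1/q}+L\big).
$$
By \eqref{kappa}, and since the annulus $|x|<|y|<2|x|$ contributes at most $CL^q$,
$$
\kappa(x)\ge c\int_{|y|>|x|}|f|^qK\,dy-CL^q .
$$
By symmetry,
$$
\iint_{\ve<|x|<|y|}|f(x)|^qK(x)\,|f(y)|^qK(y)\,dxdy=\tfrac12X^2 .
$$
Using Young's inequality we arrive at
$$
X'\le-cX^2+CL^q(X+L^q)\le-c_1X^2+\frac{C_1}{t^2}\,.
$$
Choose $A$ with $c_1A^2\ge A+C_1$. For each $\tau>0$, the function $A/(t-\tau)$ is a supersolution of this inequality on $(\tau,T]$, and it is infinite at $t=\tau$. Hence it lies above $X$. Letting $\tau\to0$ we get $X(t)\le A/t$. Since $A$ depends neither on $\ve$ nor on $x_0$, this proves (i). \qed

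\subsection{Solving backwards. Proof of (ii) and (iii)}

\noindent$\bullet$ For bounded continuous $f$ let $|f|_*=\Lambda(f)^{1/q}$. This is a seminorm, because $q\ge1$. Given two points with $|x-y|=r$, we average the inequality
$$|f(x)-f(y)|^q\le C\big(|f(x)-f(z)|^q+|f(y)-f(z)|^q\big)$$
over $z\in B_r(x)$, and find that $[f]_\gamma\le C|f|_*$. By \eqref{kappa}, it follows that $\kappa\le C|f|_*^q$ for every choice of the centre. So \eqref{split} and Lemma \ref{lem.rem}, with $\ve\to0$, give
\begin{equation}\label{self}
|\LL f|_*\le C\,|f|_*^{q+1}.
\end{equation}
When $|f|_*$ is finite, $\LL f$ is also bounded and continuous, and \eqref{Phi} implies
\begin{equation}\label{lip}
\|\LL f_1-\LL f_2\|_\infty\le2(q+1)\big(\Lambda(f_1)+\Lambda(f_2)\big)\|f_1-f_2\|_\infty .
\end{equation}
Consider the set of $u\in C([0,T];C_b(\ren))$ with $|u(t)|_*\le2|f|_*$ for all $t$. It is closed under uniform convergence, by Fatou's lemma. If $T\Lambda(f)$ is small enough, the map
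$$
u\mapsto f+\int_t^T\LL u(\tau)\,d\tau
$$
preserves this set, by \eqref{self} and Minkowski's inequality, and it is a strict contraction, by \eqref{lip}. Its fixed point solves \eqref{eq} pointwise. It is uniformly $C^\gamma$ in space and $\gamma>s$, so it is a bounded solution in the sense of Section \ref{sec.prel}. Uniqueness follows from Theorem \ref{thm.back}. This proves (ii).

\smallskip

\noindent$\bullet$ By \eqref{Phi}, the difference $w=u-v$ satisfies
$$
w(t)=w(T)+\int_t^T\mathcal A(\tau)w(\tau)\,d\tau,\qquad\mathcal A(\tau)\varphi(x)=\int a(x,y,\tau)\,(\varphi(x)-\varphi(y))\,dy .
$$
The kernel $a$ is nonnegative and symmetric, and $\int a(x,y,\tau)\,dy\le C/\tau$ by (i). By Schur's test, $\mathcal A(\tau)$ has norm at most $2C/\tau$ on every $L^r$. Iterating the identity, we write $w(t)$ as a uniformly convergent series whose $n$-th term has $L^r$ norm at most
$$\frac{(2C\log(T/t))^n}{n!}\,\|w(T)\|_{L^r}.$$
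Summing over $n$ gives (iii). \qed

\section{Comments and open problems}\label{sec.comm}

We end with some complements, and with the cases that our arguments do not reach.

\medskip

\noindent$\bullet$ The optimal exponent for $\gamma\ge1+\alpha_0$ remains unknown, and the number $\alpha_0$ given by the proof is small. We do not expect the exponent to be $\gamma$ for all $s$. Indeed, for $s=1$ the Barenblatt solution has a singular term of order $|x|^{p/(p-1)}$ at its maximum, and $p/(p-1)<p/(p-2)$.

\medskip

\noindent$\bullet$ We do not know whether Theorem \ref{thm.range} holds for $2<p<3$. A slightly weaker description of the range is valid whenever $\gamma<1$. Let $f$ be bounded and $C^\theta$, with $\gamma<\theta\le1$. Then $\Lambda(f)\le C_\theta(\|f\|_\infty+[f]_\theta)^q$. Inequality \eqref{lip} holds for all $q>0$, and applying it to translates of $f$ gives $[\LL f]_\theta\le C\Lambda(f)[f]_\theta$. So the fixed point argument works in $C^\theta$ for a short time. Hence the values at positive times of bounded solutions in $\ren$ include all bounded $C^\theta$ functions, and they are all in $C^\gamma$.

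\medskip

\noindent$\bullet$ Theorems \ref{thm.reg} and \ref{thm.frozen} are local, but Theorems \ref{thm.back} and \ref{thm.range} concern the whole space. In Problem DP the natural boundary behaviour is ${\rm dist}(x,\partial\Omega)^s$, see \cite{V16,IMS}. Since $s<\gamma$, the linearized operator should be unbounded near $\partial\Omega$. We leave backward uniqueness open for Problem DP, and also for Problem CP when $p<2/(1-s)$.

\medskip

\noindent$\bullet$ By \cite{V16}, for every nontrivial nonnegative solution of Problem DP the rescaled function $t^{1/(p-2)}u(x,t)$ converges uniformly to the profile $F$. For $p>2/(1-s)$, Theorem \ref{thm.frozen} shows that this convergence comes with no eventual regularization. The solution forgets the size and shape of its datum, but it keeps its singular set at every finite time.

\bigskip

\noindent{\bf Keywords.} Fractional $p$-Laplacian, nonlinear diffusion, optimal regularity, backward uniqueness.

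\medskip

\noindent{\bf Mathematics Subject Classification.} 35B65, 35K65, 35R11, 47H20.

\end{document}
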